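\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\Large\bf Loop $O(n)$ model on the hexagonal lattice by separation of variables:}\\[3pt]
{\Large\bf Free energy, central charge and Nienhuis' exponents on the cylinder}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}\small
\textbf{Abstract.} We consider the loop $O(n)$ model on the hexagonal lattice, for every $0\le n\le2$, at Nienhuis' points $x=(2\pm\sqrt{2-n})^{-1/2}$. On a cylinder of width $L$ we determine the logarithm of the leading transfer matrix eigenvalue up to $o(1/L)$, in each sector with a fixed number $k$ of crossing paths. This proves Baxter's formula for the free energy. It also proves that the finite-size amplitudes are the predicted central charge and $k$-leg exponents, on the whole dilute branch and on the dense branch for $n>1$. As a consequence, for $0<n\le 2$ loop lengths in planar domains do not have uniformly exponential tails at either point; to our knowledge this was open for $0<n<1$. The main tool is a separation of variables (SOV) characterization of the spectrum of the Izergin--Korepin transfer matrix by a finite system of quadratic equations. It turns real solutions of the Bethe equations into eigenvalues without the use of Bethe vectors.
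\end{quote}

\tableofcontents

\section{Introduction}

The subject of this paper is the loop $O(n)$ model on the hexagonal lattice \cite{DMNS}. A family of disjoint loops receives the weight $x$ for each visited vertex and $n$ for each loop. The model contains the self-avoiding walk ($n=0$), as well as the Ising model and site percolation on the triangular lattice ($n=1$). Nienhuis \cite{N82} predicted that for $0\le n\le2$ it is critical at
\[
x_c(n)=\big(2+\sqrt{2-n}\,\big)^{-1/2},
\]
and that $\tilde x_c(n)=(2-\sqrt{2-n})^{-1/2}$ lies in a second critical phase, called dense. Write $n=-2\cos\pi g$, with $g\in[1,\frac32]$ at $x_c$ and $g\in[\frac12,1]$ at $\tilde x_c$. The predicted central charge and $k$-leg exponents\footnote{See also \cite{DS} for the $k$-leg exponents.} are
\begin{equation}\label{pred}
c=1-\frac{6(g-1)^2}{g},\qquad X_k=\frac{gk^2}{8}-\frac{(g-1)^2}{2g}.
\end{equation}
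Baxter \cite{Bax} computed the free energy at these points by Bethe ansatz. Batchelor and Bl\"ote \cite{BB} and Suzuki \cite{Suz} recovered (\ref{pred}) from the finite-size corrections to his solution.\footnote{The underlying integrable model is that of Izergin and Korepin \cite{IK,VR}; see \cite{BNW,N90,WBN}.}

Much less has been proved. For $n=1$ there are the conformal invariance theorems \cite{Sm,SW,CS}. For $n=0$, Duminil-Copin and Smirnov \cite{DCS} showed that $x_c(0)$ is the critical point. For $1\le n\le2$, Duminil-Copin, Glazman, Peled and Spinka \cite{DGPS} showed that there are macroscopic loops at $x_c(n)$.\footnote{See \cite{GL} for $n=2$ and \cite{PS} for a survey.} Their proof uses a positive association property that is not available for $n<1$. For non-integer $n$ we know of no proof of the free energy formula or of the value of any exponent. For $0<n<1$ we know of no proof that exponential decay fails at $x_c(n)$.

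The Bethe ansatz computations leave three points open: that the chosen solution of the Bethe equations gives an eigenvalue, that this eigenvalue is the leading one, and that the roots are distributed as assumed. For the six-vertex model such questions have been treated rigorously in \cite{YY66,Koz,DKKMT}. The present model is harder in several ways. Its transfer matrix is not Hermitian, its Bethe equations have no free fermion point in the range where the weights are positive, and the Yang--Yang convexity argument fails on the dilute branch for $n<1$.

Our starting point is the idea by which Niccoli \cite{Nic} solved the open XXZ chain within Sklyanin's SOV method \cite{Skl}. The eigenvalues satisfy quadratic relations at the inhomogeneity parameters, and separation of variables shows that these relations, in a known class of trigonometric polynomials, are \emph{sufficient} as well as necessary. We prove such a statement for the Izergin--Korepin model. The relations themselves are known \cite{Hao,MDP}.\footnote{The difference between necessity and sufficiency of such relations is stressed in \cite{NT}.} To prove sufficiency we follow Maillet and Niccoli \cite{MN} in using products of transfer matrices to generate the separated basis.

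With this criterion there is no Bethe vector whose non-vanishing must be checked, and no need for the solution of the Bethe equations to be unique. A connected set of real solutions is enough to carry the Perron--Frobenius eigenvalue from $n=2$, where the model reduces to a six-vertex model, to every other $n$. Such a set is provided by degree theory, which Goldbaum \cite{Gol} used in a similar way for the Lieb--Wu equations. The large $L$ analysis is a real-variable version of the nonlinear integral equation method of Kl\"umper, Batchelor and Pearce \cite{KBP} and of Destri and de Vega \cite{DdV}, with an a priori bound that makes it rigorous.

The main result is Theorem \ref{main}. It is proved in Sections \ref{s:sov}--\ref{s:asym}, and its consequences are drawn in Section \ref{s:cor}.

\section{Loop $O(n)$ model and Izergin--Korepin transfer matrix}

We use the parametrization
\begin{equation}
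\frac\pi8\le\lambda\le\frac{3\pi}8,\qquad n=-2\cos4\lambda,\qquad x=\frac1{2\cos\lambda},\qquad \gamma=\pi-2\lambda,\qquad g=\frac{2\gamma}\pi .
\end{equation}
The range $\lambda\le\pi/4$ is the dilute branch $x=x_c(n)$, and $\lambda\ge\pi/4$ is the dense branch $x=\tilde x_c(n)$.

\subsection{The model on a cylinder}

Let $L$ be even. Draw the hexagonal lattice with one family of edges horizontal, and wrap it on a vertical cylinder so that each \emph{layer} consists of $L/2$ horizontal edges and their $L$ vertices. Consecutive layers are joined by $L$ slanted edges. A piece of $M$ layers has height over circumference equal to $M/(\sqrt3L)$, and it has $L$ dangling half-edges at each end.

For $0\le k<L$, let $Z^{(k)}_{L,M}$ be the total weight of the vertex-disjoint families consisting of $k$ paths, each joining a bottom half-edge to a top half-edge, and any number of loops. The weight is $x$ per visited vertex, $n$ per contractible loop and $\tilde n=2\cos\phi$ per non-contractible loop. For $k\ge1$ there are no non-contractible loops. We assume
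\begin{equation}\label{range}
0\le\phi\le\pi/2\ \text{ and }\ \phi<\gamma\quad\text{if }k=0,\qquad\qquad\phi=0\quad\text{if }k\ge1 .
\end{equation}

A \emph{link state} records the connections below a given height. It consists of disjoint arcs in the lower half-cylinder, which join pairs of the $L$ sites, and of $k$ \emph{defects}, which join sites to the bottom. The remaining sites are empty, and the winding of the defects is forgotten. Adding a layer defines a matrix $T_k$ with non-negative entries, where joining two defects has weight zero. We shift the labels of the sites by one at each layer, so that the horizontal edges always lie over the same pairs of labels. Then $Z^{(k)}_{L,M}$ is the sum of the entries of $T_k^M$ between states without arcs. Let $\Lambda_{L,k}$ be the spectral radius of $T_k$.

\begin{lemma}\label{prim}
Unless $k=n=\tilde n=0$, the matrix $T_k$ is primitive. Hence $\Lambda_{L,k}$ is an algebraically simple eigenvalue, and $M^{-1}\log Z^{(k)}_{L,M}\to\log\Lambda_{L,k}$ as $M\to\infty$.
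\end{lemma}

\begin{proof}
A layer can always pass all strands on without using a horizontal edge, so $T_k^L$ has positive diagonal. Any two neighbouring sites lie under a horizontal edge in one of two consecutive layers. Therefore $T_k^L$ contains the following moves: displacing an end to a neighbouring empty site, creating an arc on two neighbouring empty sites, and joining two neighbouring ends.

The first two moves produce any link state from any state without arcs. Conversely, as long as there is an arc and another strand, we can remove an arc by joining one of its ends to an adjacent end of another strand. For $k=0$ the last arc can be closed on either side of the cylinder, and one of the weights $n,\tilde n$ is positive.
\end{proof}

\begin{theorem}\label{main}
Fix $\lambda\in[\frac\pi8,\frac{3\pi}8]$, $k\ge0$ and $\phi$ as in (\ref{range}). As $L\to\infty$ through even integers,
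\begin{equation}\label{result}
\log\Lambda_{L,k}=Lf+\frac{2\pi}{\sqrt3\,L}\left(\frac1{12}-\frac{gk^2}8-\frac{\phi^2}{2\pi^2g}\right)+o(1/L),
\end{equation}
where the free energy per vertex is
\begin{equation}\label{f}
f=\log x+\int_0^\infty\frac{\sinh(\lambda\omega)\,\sinh\big((\frac\pi2-\lambda)\omega\big)}{\sinh(\pi\omega/2)\,\big(2\cosh\lambda\omega-1\big)}\,\frac{d\omega}\omega .
\end{equation}
\end{theorem}

\subsection{The commuting family and its basic properties}

A square \emph{face} with edges W, S, E, N and parameter $u$ is the formal sum of nine tiles with the following weights \cite{BNW,N90}:
\[
\begin{array}{ll}
\text{empty}& w_0(u)=\sin2\lambda\sin3\lambda+\sin u\sin(3\lambda-u),\\
\text{one arc, WN or SE}& w_1(u)=\sin2\lambda\sin(3\lambda-u),\\
\text{one arc, WS or NE}& w_2(u)=\sin2\lambda\sin u,\\
\text{one segment, WE or SN}& w_3(u)=\sin u\sin(3\lambda-u),\\
\text{arcs WN and SE}& w_4(u)=\sin(2\lambda-u)\sin(3\lambda-u),\\
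\text{arcs WS and NE}& w_5(u)=\sin u\sin(u-\lambda).
\end{array}
\]
When tiles are glued, occupancies must match and contractible loops are replaced by the factor $n$.

A \emph{cup} on two edges is the sum of the empty diagram and the arc. A \emph{triangle} on three edges is the empty diagram plus $x$ times each of the three arcs. Put $s_0=\sin2\lambda\sin3\lambda$. The weights show that the face factorizes at four points:
\begin{itemize}
\item at $u=0$ it is $s_0$ times the diagram that carries W to N and S to E;
\item at $u=3\lambda$ it is $s_0$ times a cup on W, S and a cup on N, E;
\item at $u=\lambda$ it is $w_0(\lambda)$ times two glued triangles, containing W, N and S, E;
\item at $u=2\lambda$ it is $w_0(\lambda)$ times two glued triangles, containing W, S and N, E.
\end{itemize}

The faces satisfy the Yang--Baxter equation \cite{N90}. We also use the standard inversion and fusion identities, each of which is a finite trigonometric check (see \cite{MDP}). Consider a column of two faces, the lower with parameter $u+\delta$ and the upper with parameter $u$.
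\begin{itemize}
\item[(i)] If $\delta=3\lambda$ and a cup is attached to the two W edges, the result is $w_4(u)w_4(-u)$ times the identity from bottom to top, together with a cup on the two E edges.
\item[(ii)] If $\delta=2\lambda$ and a triangle is attached to the two W edges, the result is $\sin(2\lambda+u)\sin(3\lambda-u)$ times a single face with parameter $u+\lambda$, followed on its right by a triangle on the two E edges.
\end{itemize}

Take a periodic row of $L$ faces with parameters $u-\theta_1,\dots,u-\theta_L$, and sum over the orientations of all strands. Give each left or right quarter turn the factor $e^{\pm i\nu/4}$, where $\nu=\pi-4\lambda$. Edges now carry spins $s\in\{1,0,-1\}$, with $s=1$ for an arrow pointing up or right. Give the horizontal edge between columns $L$ and $1$ the factor $e^{i\phi s}$. This defines the Izergin--Korepin transfer matrix $t(u)$ on $(\mathbb C^3)^{\otimes L}$. We write $t_k(u)$ for its block of total spin $k\in\{-L,\dots,L\}$.

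The phase of an oriented diagram depends only on its isotopy class. A contractible loop contributes $2\cos\nu=n$, and a non-contractible one $2\cos\phi$. So identities between diagrams on the cylinder hold for $t(u)$ with any $\phi$. In particular the $t(u)$ commute, by the Yang--Baxter equation.

\begin{proposition}\label{basic}
{\sf I)} With $\theta_{ab}=\theta_a-\theta_b$, for every $a$,
\begin{equation}\label{disc}
t(\theta_a)\,t(\theta_a+3\lambda)=c_a,\qquad t(\theta_a)\,t(\theta_a+2\lambda)=c'_a\,t(\theta_a+\lambda),
\end{equation}
where $c_a=\prod_{b=1}^Lw_4(\theta_{ab})w_4(-\theta_{ab})$ and $c'_a=\prod_{b=1}^L\sin(2\lambda+\theta_{ab})\sin(3\lambda-\theta_{ab})$.

{\sf II)} $t_k(u)$ is a Laurent polynomial in $e^{2iu}$ with exponents in $[-L,L]$, and
\begin{equation}\label{lead}
\lim_{u\to\mp i\infty}\frac{t_k(u)}{\prod_aw_3(u-\theta_a)}=1+2\cos(\phi\pm k\gamma).
\end{equation}

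{\sf III)} Let $\theta_a=(-1)^a\lambda/2$, $\lambda\ne\pi/3$, $k\ge0$, and $\phi=0$ if $k\ge1$. Then $T_k$ and $(s_0w_0(\lambda))^{-L/2}t_k(\lambda/2)$ have the same characteristic polynomial.
\end{proposition}

\begin{proof}
{\sf I)} Put the row with parameter $\theta_a$ on top of the row with parameter $\theta_a+\delta$. In column $a$ both faces factorize. They leave a cup (if $\delta=3\lambda$) or a triangle (if $\delta=2\lambda$) on the two E edges. Move it through the other $L-1$ columns by (i) or (ii). When it returns to column $a$, it combines with the remaining cup to give the identity, or with the remaining triangle to give the face with parameter $\lambda$. Collecting the scalars gives (\ref{disc}).

{\sf II)} A row contains an even number of tiles with weights $w_1,w_2$, which gives the polynomial form. As $u\to\mp i\infty$, the ratios of $w_0,w_1,w_2,w_4,w_5$ to $w_3$ tend to $1,0,0,e^{\pm i\gamma},e^{\mp i\gamma}$. The limiting vertex weight is therefore $e^{\pm i\gamma ss'}$ when the horizontal spin $s$ and the vertical spin $s'$ are both unchanged.

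The only other possible vertices exchange a spin $1$ with a spin $-1$. Since $\gamma-\nu/2=\pi/2$, one of the two exchanges has limiting weight zero. The remaining one is
\begin{equation}\label{exch}
(s,s'):\ (1,-1)\to(-1,1)\ \text{ as }u\to-i\infty,\qquad(-1,1)\to(1,-1)\ \text{ as }u\to+i\infty .
\end{equation}
It cannot occur in a periodic row, and (\ref{lead}) follows.

{\sf III)} At $u=\lambda/2$ the faces have parameters $\lambda$ and $0$ alternately. The two triangles of a face with parameter $\lambda$ are the two vertices of a horizontal edge, so the normalized row is one layer of the hexagonal lattice, including the shift of labels.

Map each link state to the sum over the orientations of its arcs, with the defects pointing up and with the above phases. This map intertwines the two matrices, because two defects pointing up cannot be joined and a defect has zero total turning.\footnote{Compare \cite{MDSA} for the dense Temperley--Lieb case.} Orienting all arcs counterclockwise is a bijection from link states to spin configurations of total spin $k$; its inverse is the cyclic matching of parentheses. So for a given set of empty sites, the term of the map of highest degree in $e^{i\nu/2}$ is an invertible monomial matrix. The map is thus invertible for generic $\lambda$, and the claim follows by continuity.
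\end{proof}

\section{SOV characterization of the spectrum}\label{s:sov}

\subsection{Completeness of the discrete system}

Call the parameters \emph{admissible} if
\begin{equation}\label{adm}
\sin2\lambda\sin3\lambda\ne0,\qquad\theta_{ab}\notin\{0,\pm\lambda,\pm2\lambda,\pm3\lambda\}+\pi\mathbb Z\quad(a\ne b).
\end{equation}
Then $c_ac'_a\ne0$. Fix $\alpha\in\mathbb C$, and let $\mathbf t(u)$ be the direct sum over $k$ of the blocks $t_k(u)$, where block $k$ has the twist $\phi=\alpha-k\gamma$. By (\ref{lead}), the top coefficient of $\mathbf t(u)$ is a scalar. By an \emph{eigenvalue function} we mean a diagonal entry of a simultaneous triangularization of this commuting family.

\begin{theorem}\label{sov}
For admissible parameters, the eigenvalue functions of $\mathbf t(u)$ are exactly the Laurent polynomials $\tau(u)$ in $e^{2iu}$, with exponents in $[-L,L]$, that have the same top coefficient as $\mathbf t(u)$ and satisfy (\ref{disc}) for $a=1,\dots,L$.
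\end{theorem}

\begin{proof}
The conditions are necessary by Proposition \ref{basic}. For the converse, let $\tau(u)$ be any commuting family, scalar or operator valued, that satisfies them. For $h\in\{1,0,-1\}^L$ put
\[
\tau_h=\prod_{a:\,h_a=1}\tau(\theta_a)\prod_{a:\,h_a=-1}\tau(\theta_a+3\lambda).
\]
We claim that
\begin{equation}\label{M}
\tau(u)\,\tau_h=\sum_{h'}\mathsf M_{hh'}(u)\,\tau_{h'}
\end{equation}
for a $3^L\times3^L$ matrix $\mathsf M(u)$ that does not depend on $\tau$ and is analytic in the admissible complex parameters $(\lambda,\alpha,\theta)$.

We use induction on $\sum_a|h_a|$. Since the top coefficient is known, $\tau(u)$ is given by interpolation at any $2L$ nodes that are distinct modulo $\pi$. We choose two nodes for each $a$. Let $h^a$ be $h$ with $h_a$ replaced by $0$.
\begin{itemize}
\item If $h_a=0$, take $\theta_a$ and $\theta_a+3\lambda$. Multiplication by $\tau$ at these nodes changes $h_a$ to $\pm1$.
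\item If $h_a=1$, take $\theta_a+3\lambda$ and $\theta_a+2\lambda$. By (\ref{disc}),
\[
\tau(\theta_a+3\lambda)\tau_h=c_a\tau_{h^a},\qquad\tau(\theta_a+2\lambda)\tau_h=c'_a\,\tau(\theta_a+\lambda)\tau_{h^a}.
\]
\item If $h_a=-1$, take $\theta_a$ and $\theta_a+\lambda$. By (\ref{disc}),
\[
\tau(\theta_a)\tau_h=c_a\tau_{h^a},\qquad\tau(\theta_a+\lambda)\tau_h=(c_a/c'_a)\,\tau(\theta_a+2\lambda)\tau_{h^a}.
\]
\end{itemize}
The nodes are distinct by (\ref{adm}), and the induction hypothesis applies to $h^a$. This proves (\ref{M}). For a scalar solution $\tau$, the vector $(\tau_h)_h$ is non-zero because $\tau_0=1$. Hence $\tau(u)$ is an eigenvalue of $\mathsf M(u)$.

Next we find an open set of parameters on which $\mathbf t$ has $3^L$ distinct eigenvalue functions. Take $\theta_a=ia\xi$ with $\xi\to+\infty$, and divide $\mathbf t(\theta_a)$ by $s_0\prod_{b\ne a}w_3(\theta_{ab})$. In this row the spin $s_a$ leaves column $a$ to the right, crosses all the other columns, and exits at the top of column $a$. Regard it as the spin of site $a$ throughout. By (\ref{exch}), each exchange that survives in the limit moves a spin $1$ to the site with the larger index. So the $L$ limiting matrices are all triangular with respect to $\sum_bbs_b$. Their diagonal entries are
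\[
\exp\Big(is_a\Big[\alpha-k\gamma+\gamma\sum_{b>a}s_b-\gamma\sum_{b<a}s_b\Big]\Big).
\]
If $e^{2i\alpha}$ is not an integer power of $e^{i\gamma}$, this entry determines $s_a$. A generic linear combination of the limiting matrices then has simple spectrum, and this persists for large $\xi$ and nearby parameters.

On this open set, for generic $u$, the $3^L$ distinct eigenvalues of $\mathbf t(u)$ are eigenvalues of $\mathsf M(u)$. So the two matrices have the same characteristic polynomial. By analyticity this holds for all $u$ and all admissible parameters. Any scalar solution $\tau(u)$ is therefore an eigenvalue of $\mathbf t(u)$ for every $u$. Being analytic in $u$, it equals one of the finitely many eigenvalue functions.
\end{proof}

\textbf{Remark:} For generic parameters and a generic covector $\langle\Omega|$, the covectors $\langle\Omega|\mathbf t_h$ form a basis in which the eigenvectors have the factorized coordinates $\tau_h$. This is the separated basis.

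\subsection{Eigenvalues from real Bethe roots}

For $0<\mu<\pi$ define
\[
p_\mu(y)=2\arctan(\tanh y\,\cot\mu),\qquad e^{ip_\mu(y)}=\frac{\sin(\mu+iy)}{\sin(\mu-iy)},\qquad p_\mu'(y)=\frac{2\sin2\mu}{\cosh2y-\cos2\mu}.
\]
Note that $p_\mu(\pm\infty)=\pm(\pi-2\mu)$. With $m=L-k$ and $I_j=j-(m+1)/2$, we study equations of the form
\begin{equation}\label{BE}
P(y_j)+\sum_{l=1}^m\Theta(y_j-y_l)=2\pi I_j+\phi,\qquad y_1<\dots<y_m\ \text{ real}.
\end{equation}
Take $\theta_{2b-1}=-\sigma+i\xi_b$ and $\theta_{2b}=\sigma+i\xi_b$, with $\xi_b$ real and $0<\sigma\le\lambda/2$. The relevant functions are then
\begin{equation}\label{PT}
P(y)=\sum_{b=1}^{L/2}(p_{\lambda-\sigma}+p_{\lambda+\sigma})(y-\xi_b),\qquad\Theta=p_\lambda-p_{2\lambda}.
\end{equation}
Put $Q(u)=\prod_j\sin(u-iy_j)$ and $W_r(u)=\prod_aw_r(u-\theta_a)$. The analytic Bethe ansatz expression \cite{VR,BNW} is $\tau=\tau_1+\tau_2+\tau_3$, where
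\begin{align}
\tau_1(u)&=(-1)^me^{i\phi}\,W_4(u)\frac{Q(u+\lambda)}{Q(u-\lambda)},\qquad
\tau_2(u)=W_3(u)\frac{Q(u)\,Q(u-3\lambda)}{Q(u-\lambda)Q(u-2\lambda)},\notag\\
\tau_3(u)&=(-1)^me^{-i\phi}\,W_5(u)\frac{Q(u-4\lambda)}{Q(u-2\lambda)}.\label{tau}
\end{align}

\begin{corollary}\label{bethe}
Let $\lambda\in[\frac\pi8,\frac\pi4]$, let the parameters be admissible, and let $y$ solve (\ref{BE}), (\ref{PT}). Then $\tau$ is an eigenvalue function of $\mathbf t$ with $\alpha=\phi+k\gamma$. It belongs to the block $t_k$, provided that neither $(k-k')\gamma$ nor $\phi-k'\gamma$ lies in $\pi\mathbb Z$ for any integer $k'\ne k$ with $|k'|\le L$.
\end{corollary}

\begin{proof}
The only possible poles of $\tau$ are simple, at $iy_j+\lambda$ and $iy_j+2\lambda$ modulo $\pi$. Both residues vanish if
\[
(-1)^me^{i\phi}\prod_a\frac{\sin(\lambda-iy_j+\theta_a)}{\sin(\lambda+iy_j-\theta_a)}=-\frac{Q(iy_j+\lambda)Q(iy_j-2\lambda)}{Q(iy_j-\lambda)Q(iy_j+2\lambda)},
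\]
and this is the exponential of (\ref{BE}). As $u\to\mp i\infty$, the ratios of $\tau_1,\tau_2,\tau_3$ to $W_3$ tend to $e^{i(\phi\pm k\gamma)}$, $1$, $e^{-i(\phi\pm k\gamma)}$. So $\tau$ is a Laurent polynomial with the two extreme coefficients (\ref{lead}).

We have $Q(\theta_a+j\lambda)\ne0$ for $|j|\le2$. From the zeros of the weights, $\tau$ equals $\tau_1$ at $\theta_a$, $\tau_1+\tau_2$ at $\theta_a+\lambda$, $\tau_2+\tau_3$ at $\theta_a+2\lambda$, and $\tau_3$ at $\theta_a+3\lambda$. Direct substitution gives
\begin{gather*}
\tau_1(\theta_a)\tau_3(\theta_a+3\lambda)=c_a,\\
\tau_1(\theta_a)\tau_2(\theta_a+2\lambda)=c_a'\tau_1(\theta_a+\lambda),\qquad\tau_1(\theta_a)\tau_3(\theta_a+2\lambda)=c_a'\tau_2(\theta_a+\lambda).
\end{gather*}
So (\ref{disc}) holds and Theorem \ref{sov} applies. Finally, the bottom coefficient in block $k'$ is proportional to $1+2\cos(\alpha-2k'\gamma)$. Under the stated condition it differs from that of $\tau$ for all $k'\ne k$.
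\end{proof}

\section{Identification of the leading eigenvalue}

The hexagonal lattice corresponds to $\sigma=\lambda/2$ and $\xi_b=0$, that is, to
\begin{equation}\label{hex}
P=Lp,\qquad p=\tfrac12(p_{\lambda/2}+p_{3\lambda/2}),\qquad\Theta=p_\lambda-p_{2\lambda}.
\end{equation}
Only $\tau_1$ contributes at $u=\lambda/2$. With the normalization of Proposition \ref{basic}, its value is
\begin{equation}\label{Lam}
\Lambda(y)=e^{i\phi}x^L\prod_{j=1}^m\frac{\sin(3\lambda/2-iy_j)}{\sin(\lambda/2+iy_j)}.
\end{equation}

\begin{theorem}\label{ident}
For all $\lambda\in[\frac\pi8,\frac{3\pi}8]$, $L>k$ and $\phi$ as in (\ref{range}), there is a solution $y$ of (\ref{BE}), (\ref{hex}) with $\Lambda(y)=\Lambda_{L,k}$.
\end{theorem}

\subsection{Real solutions of the Bethe equations}

\begin{lemma}\label{real}
Let $P$ and $\Theta$ be real analytic, with $\Theta$ odd. Suppose that they converge exponentially fast to $P(\pm\infty)=\pm L\gamma$ and $\Theta(\pm\infty)=\pm(\pi-\gamma)$, and that $|\phi|<(k+1)\gamma$.

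{\sf I)} Let $\phi$, and $P,\Theta$ in the uniform norm, depend continuously on a parameter in a compact set. Then the solutions of (\ref{BE}) stay in a compact subset of $\{y_1<\dots<y_m\}$.

{\sf II)} If $P'>0$ and $\Theta'\ge0$, then (\ref{BE}) has exactly one solution, and the Jacobian there is positive definite.
\end{lemma}

\begin{proof}
{\sf I)} Two roots cannot merge, because the $I_j$ are distinct. Suppose that along a sequence of solutions exactly $r\ge1$ roots tend to $+\infty$, while the others stay bounded above. Add the last $r$ equations. The terms that couple these roots to each other cancel, and the limit is
\[
r\big[L\gamma+(m-r)(\pi-\gamma)\big]=\pi r(m-r)+r\phi .
\]
This says $\phi=(k+r)\gamma$, which is excluded. The argument at $-\infty$ is the same.

{\sf II)} The equations describe the critical points of the Yang--Yang action \cite{YY69}
\[
\mathcal Y=\sum_j\int_0^{y_j}P+\sum_{j<l}\int_0^{y_j-y_l}\Theta-\sum_j(2\pi I_j+\phi)y_j ,
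\]
whose Hessian is positive definite. We have $2\sum_jI_jy_j\le\sum_{j<l}|y_j-y_l|\le(m-1)\sum_j|y_j|$. Therefore
\[
\mathcal Y\ge\big((k+1)\gamma-|\phi|\big)\sum_j|y_j|-\text{const},
\]
and there is exactly one critical point. It is ordered, because $P(y)+\sum_l\Theta(y-y_l)$ is increasing in $y$.
\end{proof}

Two computations tell us when part {\sf II)} applies. First, $(p_{\mu-\sigma}+p_{\mu+\sigma})'(y)=2\operatorname{Re}p_\mu'(y+i\sigma)$ has the sign of $\cosh2y\cos2\sigma-\cos2\mu$. Hence
\begin{equation}\label{mono}
(p_{\mu-\sigma}+p_{\mu+\sigma})'>0\qquad\text{if }\ 0\le\sigma<\mu<\pi/2,\ \ \sigma\le\pi/4 .
\end{equation}
Second, for $\Theta=p_\lambda-p_{2\lambda}$,
\begin{equation}\label{Thp}
\Theta'(y)=\frac{2\sin2\lambda\,\big[1+(1-2\cos2\lambda)\cosh2y\big]}{(\cosh2y-\cos2\lambda)(\cosh2y-\cos4\lambda)} .
\end{equation}
This is positive for $\lambda\ge\pi/6$. For $\lambda<\pi/6$ it changes sign once on $y>0$.

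\subsection{The point $n=2$}

\begin{lemma}\label{base}
For $\lambda=\pi/4$ and $\phi=0$, the unique solution of (\ref{BE}), (\ref{hex}) satisfies $\Lambda(y)=\Lambda_{L,k}$.
\end{lemma}

\begin{proof}
Let $t^{6v}(u)$ be the periodic six-vertex transfer matrix on $2L$ sites, with weights $\sin(u-\zeta_b+\eta)$, $\sin(u-\zeta_b)$, $\sin\eta$ in column $b$. We work in the sector with $m$ reversed spins. For $\sigma\in[0,\pi/4]$ put $\eta=\pi/2-\sigma$ and $\mu=(\pi-\eta)/2$. Let consecutive pairs of columns have the inhomogeneities $\{0,-\sigma\}$ and $\{\sigma,0\}$ alternately. All weights are positive at $u=\mu$. So $t^{6v}(\mu)$ is primitive, and its normalized Perron--Frobenius vector $\Psi(\sigma)$ is analytic in $\sigma$.

We recall the algebraic Bethe ansatz \cite{KBI}, for roots $v_j=\mu+iy_j$. The Bethe equations follow from (\ref{BE}) with
\[
P=\tfrac L2(p_{\mu-\sigma}+p_{\mu+\sigma}+2p_\mu),\qquad\Theta=p_\eta,\qquad\phi=0 .
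\]
When they hold, the Bethe vector $\psi=\prod_jB(v_j)|0\rangle$ satisfies
\begin{equation}\label{6v}
t^{6v}(u)\,\psi=\frac{d(u+\eta)\,q(u-\eta)+d(u)\,q(u+\eta)}{q(u)}\,\psi ,
\end{equation}
where $d(u)=\prod_b\sin(u-\zeta_b)$ and $q(u)=\prod_j\sin(u-v_j)$. By (\ref{mono}), Lemma \ref{real} applies with $2\eta$ in place of $\gamma$. So the roots are unique and analytic in $\sigma$.

At $\sigma=0$ the model is homogeneous and free fermionic. There $\psi$ is a non-zero multiple of the Slater determinant with the consecutive momenta $\pi I_j/L$. This determinant has constant phase, by Vandermonde's formula, so $\psi$ is proportional to $\Psi(0)$. The leading eigenvalue is simple, so $\psi$ is a non-zero multiple of $\Psi(\sigma)$ for small $\sigma$. By analyticity, (\ref{6v}) holds with $\Psi(\sigma)$ in place of $\psi$ for all $\sigma\in[0,\pi/4]$.

Now let $\sigma=\pi/4$. Then $\eta=\lambda$, and the pairs of inhomogeneities are $\theta_a\pm\eta/2$ with $\theta_a=(-1)^a\lambda/2$. Since $p_{5\pi/8}=-p_{3\pi/8}$, the functions $P,\Theta$ are those of (\ref{hex}).

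We use the fusion procedure \cite{KRS}. For one of the two orders within each pair, which we adopt from the start, the product of the symmetric subspaces of the pairs is invariant. After a positive rescaling of its spin basis, we have on this subspace
\begin{equation}\label{fus}
t^{6v}(u+\tfrac\eta2)\,t^{6v}(u-\tfrac\eta2)=d(u+\tfrac\eta2)\,t^{ZF}(u)+d(u+\tfrac{3\eta}2)\,d(u-\tfrac\eta2).
\end{equation}
Here $t^{ZF}$ is the spin-1 transfer matrix of Zamolodchikov and Fateev \cite{ZF}, with inhomogeneities $\theta_a$ and weights
\begin{gather*}
\sin\eta\sin2\eta+\sin u\sin(u+\eta),\quad\sin2\eta\sin(u+\eta),\quad\sin2\eta\sin u,\quad\sin u\sin(u+\eta),\\
\sin(u+\eta)\sin(u+2\eta),\quad\sin u\sin(u-\eta),\quad\sin\eta\sin2\eta .
\end{gather*}
For $\eta=\lambda=\pi/4$ these are $w_0,\dots,w_5$ and $w_4+w_5$, the last being the weight of the exchange of $1$ and $-1$. Also $\nu=0$. Hence $t^{ZF}=t$.

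The invariant subspace contains non-zero non-negative vectors of our sector, so it contains $\Psi$. Insert (\ref{6v}) into (\ref{fus}), and use $q(u)=Q(u-3\lambda/2)$ and $Q(u+4\lambda)=(-1)^mQ(u)$. One of the four terms cancels the scalar, and the other three give $t_k(u)\Psi=\tau(u)\Psi$ with $\tau$ as in (\ref{tau}). As a vector of the spin-1 chain, $\Psi$ is strictly positive, and $t_k(\lambda/2)$ has non-negative entries. So $\tau(\lambda/2)$ is its spectral radius. Proposition \ref{basic} {\sf III)} concludes the proof.
\end{proof}

\subsection{Continuation in $n$}

We use the Leray--Schauder continuation theorem \cite{LS}. Let $\Omega\subset\mathbb R^m$ be bounded and open, and let $F:[0,1]\times\bar\Omega\to\mathbb R^m$ be continuous with no zero on $[0,1]\times\partial\Omega$. If $F(0,\cdot)$ has non-zero degree, then the zero set of $F$ contains a compact connected set that meets both $s=0$ and $s=1$.

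\begin{proof}[Proof of Theorem \ref{ident}]
\emph{Step 1: a perturbed path.} Let $\lambda_1\in(\frac\pi8,\frac\pi4)$, and let $\phi_1$ satisfy (\ref{range}). For $s\in[0,1]$ put $\lambda(s)=\frac\pi4+s(\lambda_1-\frac\pi4)$. For small $\epsilon\ge0$, consider (\ref{BE}), (\ref{PT}) with
\[
\lambda=\lambda(s),\qquad\phi=s\phi_1+\epsilon,\qquad\sigma=\lambda(s)/2-\epsilon,\qquad\xi_b=b\epsilon .
\]
By Lemma \ref{real} {\sf I)}, all solutions lie in a compact subset of $\Omega=\{-R<y_1<\dots<y_m<R\}$ for some $R$. The degree at $s=\epsilon=0$ is $1$ by Lemma \ref{real} {\sf II)}, and it does not change with $\epsilon$. So for each small $\epsilon>0$ there is a compact connected set $\mathcal C_\epsilon$ of solutions $(s,y)$ that meets $s=0$ and $s=1$.

\emph{Step 2: these solutions give eigenvalues.} For small $\epsilon>0$ the parameters are admissible for all $s$. Let $\mathcal C'_\epsilon$ be the image of $\mathcal C_\epsilon$ under the continuous map $(s,y)\mapsto(s,\tau(\lambda/2))$. It is connected and has more than one point, so it has no isolated points. By Corollary \ref{bethe}, it has finitely many points over each $s$.

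The last condition of that corollary fails for only finitely many $s$. Indeed, $\gamma$ is affine and non-constant in $s$, and $\phi-k'\gamma$ is affine and equals $\epsilon-k'\pi/2\notin\pi\mathbb Z$ at $s=0$. So $\tau(\lambda/2)$ is an eigenvalue of $t_k(\lambda/2)$ at all but finitely many points of $\mathcal C'_\epsilon$. By continuity this holds at all of them.

\emph{Step 3: the eigenvalue is the leading one.} Let $\mathcal C$ be a Hausdorff limit of the sets $\mathcal C_\epsilon$ along a sequence $\epsilon\to0$. It is a compact connected set of solutions of (\ref{BE}), (\ref{hex}) that meets $s=0$ and $s=1$. By Step 2 and Proposition \ref{basic} {\sf III)}, $\Lambda(y)$ is an eigenvalue of $T_k$ at each point of $\mathcal C$.

The subset of $\mathcal C$ on which $\Lambda(y)=\Lambda_{L,k}$ is closed. It is open because $\Lambda_{L,k}$ is a simple eigenvalue (Lemma \ref{prim}), and it is non-empty by Lemma \ref{base}. So it is all of $\mathcal C$. This proves the theorem for $\frac\pi8<\lambda<\frac\pi4$.

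\emph{Step 4: the remaining parameters.} For $\frac\pi6<\lambda<\frac{3\pi}8$ the solution is unique and analytic in $(\lambda,\phi)$, by (\ref{mono}), (\ref{Thp}) and Lemma \ref{real} {\sf II)}. The eigenvalue $\Lambda_{L,k}$ is analytic too, by Lemma \ref{prim}. The identity $\Lambda(y)=\Lambda_{L,k}$ therefore extends from $\lambda<\pi/4$ to this whole connected range. The boundary values allowed in the theorem follow from Lemma \ref{real} {\sf I)} and the continuity of the spectral radius.
\end{proof}

\section{Large $L$ asymptotics}\label{s:asym}

In this section $\lambda,k,\phi$ are fixed, and $y_1<\dots<y_m$ is the solution given by Theorem \ref{ident}. We write $\hat h(\omega)=\int h(y)e^{i\omega y}dy$.

\subsection{The counting function}

Put $K=\Theta'/2\pi$. The Fourier transform of $p'_\mu/2\pi$ is $\sinh((\frac\pi2-\mu)\omega)/\sinh\frac{\pi\omega}2$. Hence
\[
1-\hat K(\omega)=\frac{\sinh((\frac\pi2-\lambda)\omega)\,(2\cosh\lambda\omega-1)}{\sinh(\pi\omega/2)}>0,\qquad1-\hat K(0)=\frac\gamma\pi .
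\]
Define the even Schwartz function $G$ by $1+\hat G=(1-\hat K)^{-1}$. The solution of $\rho=p'/2\pi+K*\rho$ is
\begin{equation}\label{rho}
\hat\rho(\omega)=\frac{\cosh(\lambda\omega/2)}{2\cosh\lambda\omega-1},\qquad\rho(y)=\frac{\cosh(2\pi y/3\lambda)}{2\lambda\cosh(\pi y/\lambda)} .
\end{equation}
It is positive and has mass $1$. Let $R(y)=\int_0^y\rho$, and define
\begin{gather*}
z(y)=Lp(y)+\sum_j\Theta(y-y_j)-\phi,\qquad N(y)=\#\{j:y_j<y\}-\frac m2,\\
S=z-2\pi N,\qquad D=2\pi(N-LR).
\end{gather*}
The Bethe equations say that $S$ jumps from $\pi$ to $-\pi$ at each root. At infinity,
\begin{equation}\label{Sinf}
D(\pm\infty)=\mp\pi k,\qquad S_\pm:=S(\pm\infty)=\pm k\gamma-\phi .
\end{equation}
Integration by parts gives $\sum_j\Theta(y-y_j)=2\pi K*N$. Also $2\pi R=p+2\pi K*R$, since both sides are odd and have the same derivative. Therefore $z=2\pi LR+K*D-\phi$, and
\begin{equation}\label{NLIE}
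S+\phi=-D+K*D,\qquad D=-(S+\phi)-G*(S+\phi),\qquad z'=2\pi L\rho-G'*S .
\end{equation}

\begin{lemma}\label{bound}
$D$ and $S$ are bounded uniformly in $L$. As $L\to\infty$, $S\to0$ and $S^2\to\pi^2/3$ in the weak-$*$ topology of $L^\infty(\mathbb R)$.
\end{lemma}

\begin{proof}
We first show that $\|K\|_1<1$. For $\lambda\ge\pi/6$ we have $K\ge0$, so $\|K\|_1=2\lambda/\pi$. For $\lambda<\pi/6$, by (\ref{Thp}), $\Theta$ increases on $y>0$ to a maximum $\Theta_*$ and then decreases to $2\lambda$. Thus $\|K\|_1=(2\Theta_*-2\lambda)/\pi$. In this range $\cot\lambda\cot2\lambda\ge1$, so for $y>0$
\[
\tan\frac{\Theta(y)}2=\frac{\tanh y}{\sin2\lambda\,(1+\tanh^2y\,\cot\lambda\cot2\lambda)}\le\frac1{2\sin2\lambda}<1 .
\]
Hence $\Theta_*<\pi/2$ and $\|K\|_1<1$.

The function $D$ jumps up by $2\pi$ at each root and decreases elsewhere. So $\|D\|_\infty$ is attained at $\pm\infty$ or as a one-sided limit at a root, where $|S|=\pi$. By (\ref{Sinf}) and (\ref{NLIE}),
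\[
\|D\|_\infty\le\max\big(\pi k,\ \pi+\phi+\|K\|_1\|D\|_\infty\big).
\]
This bounds $D$, and then $S$, uniformly in $L$.

Fix a compact interval. Since $D$ is bounded and $\rho>0$, every point of the interval lies between two consecutive roots at distance $O(1/L)$. By (\ref{NLIE}), $z'=2\pi L\rho+O(1)$. So between these two roots $S$ rises from $-\pi$ to $\pi$, with a slope that is constant up to a factor $1+O(1/L)$. The two weak limits follow.
\end{proof}

\subsection{The finite-size correction}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{ident} and (\ref{Lam}),
\[
\log\Lambda_{L,k}=L\log x+\sum_je(y_j),\qquad e(y)=\frac12\log\frac{\cosh2y-\cos3\lambda}{\cosh2y-\cos\lambda}=\frac12\int_{\lambda/2}^{3\lambda/2}p'_\mu(y)\,d\mu .
\]
The last expression gives
\[
\hat e(\omega)=\frac{2\pi\sinh((\frac\pi2-\lambda)\omega)\sinh(\lambda\omega/2)}{\omega\sinh(\pi\omega/2)} .
\]
By Plancherel's formula, $\log x+\int e\rho$ is the number $f$ in (\ref{f}).

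The function $\varepsilon=e+G*e$ has Fourier transform $2\pi\sinh(\lambda\omega/2)/[\omega(2\cosh\lambda\omega-1)]$. Inverting it gives
\[
\varepsilon'=-\frac{2\pi}{\sqrt3}\,\chi\rho,\qquad\chi(y)=\tanh\frac{2\pi y}{3\lambda}.
\]
Now $\sum_je(y_j)=L\int e\rho-\frac1{2\pi}\int e'D$. Using (\ref{NLIE}) and $\int\varepsilon'=0$, we obtain the exact formula
\begin{equation}\label{exact}
\log\Lambda_{L,k}=Lf-\frac1{\sqrt3}\int\chi\rho S .
\end{equation}

By (\ref{NLIE}) again,
\[
2\pi L\int\chi\rho S=\int\chi Sz'+\int\chi S\,(G'*S).
\]
The function $S^2$ is continuous, and $(S^2/2)'=Sz'$ away from the roots. So by Lemma \ref{bound}, and since $\int\chi'=2$,
\begin{equation}\label{t1}
\int\chi Sz'=\frac{S_+^2+S_-^2}2-\frac12\int\chi'S^2=\frac{S_+^2+S_-^2}2-\frac{\pi^2}3+o(1).
\end{equation}

The second term is the limit as $B\to\infty$, at fixed $L$, of
\[
\int_{|y|<B}dy\int dt\ \chi(y)\,G'(y-t)\,S(y)S(t).
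\]
On $|t|<B$ we symmetrize in $y$ and $t$, using that $G'$ is odd. The part $t>B$ tends to $S_+^2\int_{y<B}G(y-B)\,dy=S_+^2\hat G(0)/2$. In the same way the part $t<-B$ tends to $S_-^2\hat G(0)/2$. Thus
\begin{equation}\label{t2}
\int\chi S\,(G'*S)=\frac{S_+^2+S_-^2}2\,\hat G(0)+\frac12\iint\big(\chi(y)-\chi(t)\big)G'(y-t)S(y)S(t)\,dy\,dt .
\end{equation}
The kernel in the last integral is integrable on $\mathbb R^2$ and does not depend on $L$. By Lemma \ref{bound}, this integral tends to $0$.

Add (\ref{t1}) and (\ref{t2}), and use (\ref{Sinf}) and $1+\hat G(0)=\pi/\gamma$. This gives
\[
2\pi L\int\chi\rho S\ \longrightarrow\ \frac\pi\gamma\,(k^2\gamma^2+\phi^2)-\frac{\pi^2}3 .
\]
Inserting this into (\ref{exact}), with $\gamma=\pi g/2$, proves (\ref{result}).
\end{proof}

\section{Consequences for the loop model}\label{s:cor}

\subsection{Exponents on the cylinder}

The usual loop model has $\tilde n=n$, that is, $\phi=\pi|g-1|$. This satisfies (\ref{range}) on the whole dilute branch, and on the dense branch for $n>1$.

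\begin{corollary}
Let $\tilde n=n$. Let $x=x_c(n)$ with $0\le n\le2$, or $x=\tilde x_c(n)$ with $1<n\le2$. With $c$ and $X_k$ as in (\ref{pred}),
\[
\log\Lambda_{L,0}=Lf+\frac{\pi c}{6\sqrt3\,L}+o(1/L),\qquad\log\frac{\Lambda_{L,0}}{\Lambda_{L,k}}=\frac{2\pi X_k}{\sqrt3\,L}+o(1/L)\quad(k\ge1).
\]
If moreover $0<n<2$, then the number $\mathcal N$ of non-contractible loops under the measure defined by $Z^{(0)}_{L,M}$ satisfies
\[
\lim_{L\to\infty}\lim_{M\to\infty}\frac{\sqrt3\,L}{M}\,\mathbb E[\mathcal N]=\frac{2(g-1)}{g}\cot\pi g>0 .
\]
\end{corollary}

\begin{proof}
The first two formulae are special cases of (\ref{result}). For the last one, note that $\log Z^{(0)}_{L,M}$ is convex in $\log\tilde n$, with derivative $\mathbb E[\mathcal N]$. The limit of $M^{-1}\log Z^{(0)}_{L,M}$ is $\log\Lambda_{L,0}$, which is differentiable. The limit of $L(\log\Lambda_{L,0}-Lf)$ is differentiable too, by (\ref{result}). By convexity, both limits commute with differentiation. It remains to use $d\phi/d\log\tilde n=-\cot\phi$.
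\end{proof}

\textbf{Remark:} For $\lambda=\pi/8$, the identity
\[
\int_0^\infty\frac{\sinh as\,\sinh bs}{s\sinh ds}\,ds=\frac12\log\frac{\cos(\pi(a-b)/2d)}{\cos(\pi(a+b)/2d)}\qquad(|a|+|b|<d)
\]
gives $f=0$. So the total critical weight of $k$ disjoint self-avoiding walks crossing the cylinder decays, per unit aspect ratio, at a rate that tends to $2\pi(9k^2-4)/48$. In particular $X_1=5/48$ and $X_2=2/3$.

\subsection{Absence of exponential decay in the plane}

Say that a finite induced subgraph $H$ of the planar hexagonal lattice \emph{has no holes} if it contains every vertex enclosed by one of its cycles. Let $\mathbb P_H$ be the loop $O(n)$ measure on $H$.

\begin{corollary}
Let $0<n\le2$, and let $x=x_c(n)$ or $x=\tilde x_c(n)$. There are no constants $C,a>0$ such that
\[
\mathbb P_H(v\text{ lies on a loop of length at least }\ell)\le Ce^{-a\ell}
\]
for all $H$ without holes, all $v\in H$ and all $\ell$.
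\end{corollary}

\begin{proof}
Suppose that such constants exist, and fix an even $L\ge4$. By the moves in the proof of Lemma \ref{prim}, there is an $M_0$, depending only on $L$, with the following property. Given three ends on a boundary circle and a choice of one of them, $M_0$ further layers suffice to join the other two while continuing the chosen one.

Let $M'=M+2M_0$. Under the measure defined by $Z^{(1)}_{L,M'}$, let $\pi_M$ be the probability that some loop has length at least $M$. Condition on the crossing path. The remaining vertices lift to the region between two consecutive lifts of this path. They form a planar graph $H$ without holes, and the loops have the law $\mathbb P_H$. Hence $\pi_M\le LM'Ce^{-aM}$.

On the other hand, take any configuration counted by $Z^{(3)}_{L,M}$. Add $M_0$ layers at each end so as to close two of its three paths into a loop. This loop is contractible and has length at least $M$, and the construction is injective. Therefore
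\[
\pi_M\ge n\min(1,x)^{2LM_0}\,Z^{(3)}_{L,M}\big/Z^{(1)}_{L,M'} .
\]
Letting $M\to\infty$ gives $a\le\log(\Lambda_{L,1}/\Lambda_{L,3})$. By Theorem \ref{main}, the right side is $2\pi g/(\sqrt3L)+o(1/L)$. This is a contradiction for large $L$.
\end{proof}

\section{Conclusion and outlook}

The completeness of the discrete SOV system has allowed us to identify the leading eigenvalues of the loop $O(n)$ model at Nienhuis' points and to compute them to order $1/L$. We obtained the free energy for all $0\le n\le2$, together with the amplitudes that conformal field theory associates with the central charge and the $k$-leg exponents. We also showed that $x_c(n)$ is an upper bound for the threshold of exponential decay for all $0<n\le2$.

Three limitations should be stated. First, the exponents are obtained as decay rates on long cylinders. We have not proved the corresponding power laws in the plane, nor conformal invariance. Second, we have not proved exponential decay for $x<x_c(n)$, which is the other half of Nienhuis' prediction for the critical point. Third, on the dense branch with $n\le1$, the sector $k=0$ is covered only for $\phi<\gamma$, which excludes $\tilde n=n$. The proof of Lemma \ref{real} shows that $\phi=\gamma$ is the value at which a root can escape to infinity, and going beyond it should require one non-real root.

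The argument needs positive weights, a complete discrete system, and one parameter value at which the leading eigenvalue is known. It would be natural to try it next on the loop model in a strip, where the reflection algebra setting of \cite{Nic} should give access to the boundary exponents.

\end{document}
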